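\documentclass[reqno]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\rl}{{\mathbb{R}}}
\newcommand{\cx}{{\mathbb{C}}}
\newcommand{\zz}{{\mathbb{Z}}}
\newcommand{\hh}{{\mathbb{H}}}
\newcommand{\pp}{{\mathbb{P}}}
\newcommand{\oo}{{\mathfrak{o}}}
\newcommand{\ee}{{\mathbf{e}}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\abs}[1]{\left|{#1}\right|}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{The union problem on Stein threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct a normal Stein space of dimension three with a single singular point,
and an increasing sequence of Stein domains in it whose union is not Stein.
The union problem therefore has a negative answer in every dimension greater than two,
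even for isolated singularities. The union is a chain of manifolds overlapping in products,
and separation of variables on the overlaps shows that its Cauchy-Ri\-e\-mann operator
does not have closed range.
\end{abstract}
\maketitle

\section{Introduction}
An increasing union of Stein open subsets of $\cx^n$ is Stein by the theorem of Behnke and
Stein \cite{bs}, and the same holds in any Stein manifold \cite{dg}. The {\em union problem}
asks whether it holds in a Stein space with singularities (see \cite{fn} and
\cite[Question~2]{col}). In this note we show that it does not, already in dimension three.
In the work of Fu \cite{fu} and Chakrabarti \cite{chak}, the $\dbar$-problem
on a product is split into independent modes. In \cite{chak} this is used to prove that
$\dbar$ has closed range. We apply separation of variables in the opposite direction, to a
manifold glued together along infinitely many products, and find a mode which destroys the
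closed range property.

All complex spaces are reduced and second countable, and a {\em domain} is a connected open
set. Our main result is the following:

\begin{thm}\label{thm-union}
There is a normal Stein space $X$ of dimension three, with exactly one singular point $p$, which
has the following property. Every neighborhood of $p$ contains an increasing sequence
$U_0\subset U_1\subset\cdots$ of Stein domains of $X\setminus\{p\}$ such that
$U=\bigcup_N U_N$ is not Stein.
\end{thm}

Let $\mathcal{C}^\infty_{a,b}(U)$ denote the Fr\'echet space of smooth forms of bidegree $(a,b)$
on $U$. That $U$ is not Stein will be a consequence of the next statement, which we prove by
writing down a closed form that is not exact.

\begin{thm}\label{thm-range}
For the domain $U$ constructed for Theorem~\ref{thm-union}, the range of
\[ \dbar:\mathcal{C}^\infty_{1,0}(U)\rightarrow\mathcal{C}^\infty_{1,1}(U)\]
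is a proper dense subspace of the space of $\dbar$-closed $(1,1)$-forms.
\end{thm}

Since the example is local at $p$, it also gives algebraic examples in all higher dimensions:

\begin{cor}\label{cor-affine}
For every $n\geq 3$ there is a normal affine variety of dimension $n$, with exactly one singular
point, containing an increasing sequence of Stein domains whose union is not Stein.
\end{cor}

If no ambient Stein space is required, increasing unions of Stein manifolds which are not Stein
have been known since the work of Forn{\ae}ss \cite{for} (see also \cite{fs}).
Markoe \cite{mar} and Silva \cite{sil} showed that such a union is Stein precisely when
$H^1(U,\mathcal{O})$ vanishes, and by \cite{mar} it suffices that this group be Hausdorff.
The difficulty is thus to place an example inside a Stein space. Partial positive results
are due to Forn{\ae}ss and Narasimhan \cite{fn}, and to Col\c{t}oiu and Tib\u{a}r \cite{ct},
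who proved the disc property for increasing unions in Stein surfaces. A positive answer in all
dimensions is asserted in \cite{ala}. Theorem~\ref{thm-union} contradicts that assertion, and the
problem is still listed as open in the later paper \cite{wat}.

For the companion question, whether a locally Stein open subset of a Stein space is Stein,
Kusakabe and Ohsawa \cite{ko} recently gave a four-dimensional counterexample with
non-isolated singularities, based on the bundle of C{\oe}ur\'e and Loeb \cite{cl}
(see also \cite{pre}). Their open set contains a compact set lying in none of its Stein open
subsets, so it is not an increasing union of Stein open sets. For isolated singularities the
companion question has a positive answer \cite{an}, and Theorem~\ref{thm-union} shows that the
two problems behave differently there. We do not treat dimension two, where a positive answer
to the union problem is conjectured \cite[Conjecture~2]{col}.

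Our construction combines three known devices: finite self-maps of cusp singularities
(cf. \cite{hir,fav}), Kato's way of gluing a space to itself by a contracting map \cite{kato}, and an
infinite sequence of reducible curves, as in the examples of \cite{for,fs}. We take a family of planar
Riemann surfaces with five holes, parametrized by a cusp, and glue the outer boundary to the
holes along a self-map of the cusp of degree five. The domain $U$ runs through this one block
infinitely often, each time closer to $p$. Our expansion in modes resembles that of \cite{chak},
although $U$ is a product only along the gluing collars, and the relevant topology is
$\mathcal{C}^\infty$ rather than $L^2$.

\section{Some results from complex geometry}
This section collects the general facts we need, and proves some estimates for one holomorphic
function on a cusp.

\subsection{The Levi problem}\label{sec-levi}
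A continuous function is {\em strictly plurisubharmonic} if locally it remains plurisubharmonic
after subtracting a small positive multiple of the squared norm of a local embedding. This
property is preserved under taking the maximum of two functions. We use the following two
theorems of Grauert and Narasimhan \cite{gra,nar}. Let $W$ be a complex space with a continuous
exhaustion function $\psi$.
\begin{enumerate}
\item If $\psi$ is strictly plurisubharmonic, then $W$ is Stein.
\item If $\psi$ is strictly plurisubharmonic outside a compact set, then $W$ is holomorphically
convex, and the union $E$ of its irreducible compact analytic subsets of positive dimension is
compact and analytic.
\end{enumerate}
In case (2), the Remmert reduction maps $W$ properly onto a Stein space, contracts each
connected component of $E$ to a point, and is biholomorphic outside $E$. The target is normal
if $W$ is.

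\subsection{Gluing a space to itself}
\begin{lem}\label{lem-glue}
Let $h:W_1\to W_2$ be a biholomorphism between disjoint open subsets of a complex space $W$,
whose graph is closed in $W\times W$. Then the quotient of $W$ by the identifications
$a\sim h(a)$ is a (Hausdorff) complex space, and the quotient map is locally biholomorphic.
\end{lem}
\begin{proof}
The equivalence relation is the union of the diagonal and the graphs of $h$ and $h^{-1}$, which
are three disjoint closed sets. The quotient map is open and the relation is closed, so the quotient
is Hausdorff. Since the three sets are closed and disjoint, the quotient map is locally injective,
and the resulting transition maps are locally the identity, $h$ or $h^{-1}$.
\end{proof}

\subsection{A cusp and its self-map}\label{sec-cusp}
Let $\lambda=(1+\sqrt5)/2$ and $\oo=\zz[\lambda]$. For $\nu\in\mathbb{Q}(\sqrt5)$ we denote by
$\nu'$ its conjugate, put $\tr\nu=\nu+\nu'$, and for $z\in\cx^2$ we write
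\[ \nu z=(\nu z_1,\nu'z_2),\qquad z+\nu=(z_1+\nu,z_2+\nu'),\qquad \ee(z)=e^{2\pi i(z_1+z_2)}.\]
Set
\[ \alpha=\sqrt5\,\lambda=1+\lambda^2,\qquad \varepsilon=\lambda^4=1+\lambda\alpha .\]
Both numbers are totally positive, $\alpha\alpha'=5$ and $\varepsilon\varepsilon'=1$. The lattice
dual to $\oo$ under the trace is $\oo^*=\alpha^{-1}\oo$.

Let $\hh$ be the upper half plane. The group $G$ of maps $z\mapsto\varepsilon^nz+\nu$, with
$n\in\zz$ and $\nu\in\oo$, acts freely and properly on $\hh^2$. On $\hh^2$ we write
\[ \Imag z=y=(y_1,y_2)=\rho\,(e^{\theta},e^{-\theta}),\]
so that $\rho=\sqrt{y_1y_2}$ is $G$-invariant. It is classical (see \cite[\S2]{hir}) that
$B^*=\hh^2/G$ is completed to a normal surface $B=B^*\cup\{o\}$ by adding one point. If we put
$\rho(o)=\infty$, the sets $B_R=\{\rho>R\}$, $R>0$, form a basis of relatively compact
neighborhoods of $o$.

Since $\varepsilon\equiv1\pmod\alpha$, the formulas
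\[ \gamma(z)=z+\alpha^{-1},\qquad f(z)=\alpha z\]
define self-maps of $B^*$. The map $\gamma$ generates a free action of a group $\Gamma$ of order
five. The group $\alpha^{-1}G\alpha$ is generated by $G$ and the translation by $\alpha^{-1}$, so
$f:B^*\to B^*$ is an unramified covering with deck group $\Gamma$. We have
$\rho\circ\gamma=\rho$ and $\rho\circ f=\sqrt5\,\rho$. By normality both maps extend to $B$, fixing
$o$, and $f$ induces a biholomorphism
\begin{equation}\label{eq-quot} B_R/\Gamma\cong B_{\sqrt5R}.\end{equation}

With $\tau=\log\lambda$, multiplication by $\alpha$ adds $\tau$ to $\theta$, and multiplication by
$\varepsilon$ adds $4\tau$. We record that
\[ \cosh\tau=\frac{\sqrt5}{2},\qquad \cosh2\tau=\frac32,\qquad\cosh4\tau=\frac72 .\]

\subsection{A Poincar\'e series}\label{sec-series}
Define
\[ k=\sum_{n\in\zz}e_n,\qquad\text{where } e_n(z)=\ee(\alpha^{-1}\varepsilon^nz).\]
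Since
\begin{equation}\label{eq-modulus}
\abs{e_n}=\exp\left(-\frac{4\pi}{\sqrt5}\,\rho\cosh(\theta-\tau+4n\tau)\right),
\end{equation}
the series converges to a holomorphic function on $B$ vanishing at $o$. As
$\tr(\alpha^{-2}\varepsilon^n)\equiv\tr(\alpha^{-2})=3/5$ modulo $\zz$, we have
\begin{equation}\label{eq-semi} k\circ\gamma=\zeta^{-1}k,\qquad \zeta=e^{4\pi i/5}.\end{equation}
The functions $\abs k$ and $m=\max_n\abs{e_n}$ are $\Gamma$-invariant, so we may define
functions $\kappa$, $M$ and $\kappa_j$ on $B^*$ by
\[ \kappa\circ f=\abs k,\qquad M\circ f=m,\qquad \kappa_j=\kappa\circ\gamma^j\quad(j\in\zz/5\zz).\]
Each $\kappa_j$ is locally the modulus of a holomorphic function. The function $M$ is continuous,
satisfies $0<M<1$, and tends to $0$ at $o$.

\begin{lem}\label{lem-k}
If $R$ is large, the following hold at each point of $B_R\setminus\{o\}$:
\begin{enumerate}
\item[(a)] $\abs k\leq 1/8$, and $dk\neq0$ if $k=0$.
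\item[(b)] $\kappa_j\leq3M$ for all $j$, and $\kappa_j\geq M/4$ for at least four values of $j$.
\item[(c)] $M\circ f\leq M^{5/3}$.
\end{enumerate}
Further,
\begin{enumerate}
\item[(d)] for all large $r$, the function $k$ has a zero $z\in\hh^2$ with
$\abs{\Imag z-r(\lambda^{-1},\lambda)}<1/4$.
\end{enumerate}
\end{lem}
\begin{proof}
Every point of $B^*$ has a representative in the sector $-3\tau\leq\theta\leq\tau$. In this sector
the hyperbolic cosine in \eqref{eq-modulus} is at most $3/2$ for one of $n=0,1$. For the other $n$
it is at least $7/2$, and it grows exponentially in $\abs n$. Hence $m=\max(\abs{e_0},\abs{e_1})$,
and uniformly in the sector as $\rho\to\infty$,
\begin{equation}\label{eq-binom}
k=e_0+e_1+o(m),\qquad
\frac{\partial k}{\partial z_1}=\frac{2\pi i}{\alpha}(e_0+\varepsilon e_1)+o(m).
\end{equation}
At a zero of $k$ we get $e_1=-(1+o(1))e_0$, so $\partial k/\partial z_1\neq0$. This proves (a).

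Note that $e_1/e_0=\ee(\lambda z)$. To prove (b), choose the representative $z$ so that
$w=\alpha^{-1}z$ lies in the sector. Then $\kappa_j(z)=\abs{k(w+j\alpha^{-2})}$ and $M(z)=m(w)$.
Since $\tr(\lambda\alpha^{-2})=-1/5$, translation by $\alpha^{-2}$ multiplies $e_1/e_0$ by a primitive
fifth root of unity. So \eqref{eq-binom} gives $\kappa_j/M=\abs{1+a_j}+o(1)$, where the $a_j$ are the
vertices of a regular pentagon with center $0$ and radius at most $1$. If two vertices were within
$1/3$ of $-1$, the radius would be at least $2/3$ and the side at most $2/3$. But the side of a regular
pentagon exceeds its radius, and (b) follows.

For (c), let $a$ and $b$ be the distances of $\theta-\tau$ and $\theta-2\tau$ from $4\tau\zz$.
By \eqref{eq-modulus},
\[ \frac{\log (M\circ f)}{\log M}=\sqrt5\;\frac{\cosh a}{\cosh b}.\]
We have $b\leq\min(a+\tau,2\tau)$, and $\cosh(a+\tau)/\cosh a$ increases with $a$. Treating
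$a\leq\tau$ and $a\geq\tau$ separately, we find
$\cosh b/\cosh a\leq\cosh2\tau/\cosh\tau=3/\sqrt5$, which gives (c).

For (d), choose $z^*$ with $\Imag z^*=r(\lambda^{-1},\lambda)$ and $\ee(\lambda z^*)=-1$. At this
point $\theta=-\tau$. By \eqref{eq-binom}, uniformly for $\abs t\leq1/4$,
\[ (k/e_0)(z_1^*+t,z_2^*)\to1-e^{2\pi i\lambda t}\qquad\text{as } r\to\infty,\]
and Rouch\'e's theorem applies.
\end{proof}
An index $j$ with $\kappa_j(z)\geq M(z)/4$ will be called {\em good} at $z$.

\section{The threefold}
\subsection{Construction}\label{sec-construction}
Take $R$ as in Lemma~\ref{lem-k}; it will be enlarged once more in $\S$\ref{sec-psh}. Let
\[ Y=\left\{(z,s,v)\in B_R\times\pp^1\times\cx\;\Big|\;
v=k(z)s,\ \abs v<\tfrac12,\ \abs{\zeta^js-1}>\tfrac14\text{ for all }j\right\}.\]
We put $x=1/s$, and near $s=\infty$ the equation is to be read as $xv=k(z)$. If $k(z)\neq0$, the
fiber of $Y$ over $z$ is a disc with five holes. If $k(z)=0$, it consists of the sphere with five holes
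$\{v=0\}$ and the disc $\{s=\infty\}$, which meet in a node.

By Lemma~\ref{lem-k}(a), the threefold $Y$ is smooth outside the curve $\{z=o\}$. It is locally a
hypersurface in the product of a normal surface and a manifold, so it is Cohen-Macaulay, and hence
normal by Serre's criterion. By \eqref{eq-semi} the group $\Gamma$ acts on $Y$ by
\[ \gamma(z,s,v)=(\gamma z,\zeta s,v),\]
freely outside $\{z=o\}$. So $Y/\Gamma$ is normal, and is smooth outside $\{z=o\}$.

Let $A=\{t\in\cx\mid 1/4<\abs t<1/2\}$. We define the {\em inner} and {\em outer collars} of $Y$ by
\[ I=\{s-1\in A\},\qquad O=\{v\in A\}.\]
Both are isomorphic to the product $B_R\times A$, by the coordinates $(z,s-1)$ and $(z,v)$
respectively. Since $\abs k\leq1/8$, we have $\abs s>2$ on $O$, whereas $\abs s<3/2$ and
$\abs v<1/4$ on $I$. Distinct fifth roots of unity are more than $1$ apart, so the five translates of
$I$ are disjoint. Thus $I$ and $O/\Gamma$ may be regarded as disjoint open subsets of $Y/\Gamma$.
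By \eqref{eq-quot}, the rule
\begin{equation}\label{eq-h}
h:\ (z,v)\longmapsto\text{the point of $I$ over $f(z)$ with } s=1+v
\end{equation}
is a biholomorphism from $O/\Gamma$ onto $I\cap\{\rho>\sqrt5R\}$.

The graph of $h$ is closed. Indeed, suppose that $a_i\to a$ and $h(a_i)\to b$ in $Y/\Gamma$. The
continuous function $\min_j\abs{\zeta^js-1}$ equals $\abs{v(a_i)}$ at $h(a_i)$, and exceeds $1/4$ at $b$.
So $\abs{v(a)}>1/4$, that is, $a\in O/\Gamma$, and then $b=h(a)$.

Lemma~\ref{lem-glue} now gives a normal complex space $Z$, obtained from $Y/\Gamma$ by the
identifications \eqref{eq-h}. The image $E$ of $\{z=o\}$ is a connected curve in $Z$, and
$Z\setminus E$ is smooth.

\subsection{A strictly plurisubharmonic function}\label{sec-psh}
For $z\in B^*$ and $s\in\pp^1$ with $s^5\neq1$, set
\begin{equation}\label{eq-theta}
\Theta(z,s)=\frac1{\rho(z)^2}\sum_{J}\ \prod_{j\in J}\frac{\kappa_j(z)^2}{\abs{\zeta^js-1}^2},
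\end{equation}
where $J$ runs over the subsets of $\zz/5\zz$ with three elements. On the part of $Y$ where
$z\neq o$ and $s\neq0$, set
\[ \Theta^+(z,s,v)=\Theta(f(z),1+v).\]
Here the factor with $j=0$ is $\abs{k(z)}^2/\abs v^2=\abs x^2$, and we use this last expression to
define it where $v=0$. Both $\Theta$ and $\Theta^+$ are smooth and $\Gamma$-invariant.

\begin{lem}\label{lem-strict}
On $Y\setminus\{z=o\}$, the function $\Theta$ is strictly plurisubharmonic where $s\neq\infty$,
and $\Theta^+$ is strictly plurisubharmonic where $s\neq0$.
\end{lem}
\begin{proof}
Locally each summand in \eqref{eq-theta} has the form $\rho^{-2}\abs{F_J}^2$ with $F_J$ holomorphic,
and $\log\rho^{-2}=-\log y_1-\log y_2$ is strictly plurisubharmonic in $z$. So each summand is
plurisubharmonic, and the kernel of the Levi form of $\Theta$ is the intersection of the kernels
belonging to the summands.

Let $z\in B_R\setminus\{o\}$, let $s\in\cx$ with $s^5\neq 1$, and let $J$ consist of good indices, so that
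$F_J\neq0$. A vector in the kernel belonging to $J$ has zero $z$-component, and annihilates $dF_J$.
Such a vector can be nonzero only if
\[ \sum_{j\in J}\frac1{s-\zeta^{-j}}=0.\]
If this held for all four triples taken from four good indices, each of the four terms would vanish,
which is absurd. This proves the claim for $\Theta$. It also proves the claim for $\Theta^+$ where
$v\neq0$, since there $(f(z),1+v)$ serve as local coordinates.

At a point with $v=0$ and $s\neq0$ we have $\kappa_0(f(z))=\abs{k(z)}=0$, so $1,2,3,4$ are good at $f(z)$.
Regard $\Theta^+$ as a function of the independent variables $(z,x,v)$. All summands are again
plurisubharmonic. By the argument above, those with $0\notin J$ have common kernel
$\cx\,\partial/\partial x$. A summand with $0\in J$ is $\abs x^2$ times a positive function of $(z,v)$, so its
Levi form is positive on $\partial/\partial x$. The claim follows by restriction to $Y$.
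\end{proof}

We next compare the two functions. Write $M^+=M\circ f$, and let $\lesssim$ denote an inequality up
to an absolute constant. Lemma~\ref{lem-k}(b) gives the following bounds on $Y\setminus\{z=o\}$:
\begin{align*}
M^6\lesssim\rho^2\Theta&\lesssim M^6 &&\text{where }\abs s\leq2,\\
\rho^2\Theta&\lesssim M^6\abs x^6 &&\text{where }\abs s\geq3/2,\\
(M^+)^6\lesssim\rho^2\Theta^+&\lesssim(M^+)^4 &&\text{where }\abs s\geq3/2.
\end{align*}
For the last lower bound we have used three good indices different from $0$. By
Lemma~\ref{lem-k}(c) we have $(M^+)^4\leq M^{20/3}$. On $O$ we have
$\abs x=\abs k/\abs v\leq12M^+$. As $M\to0$ at $o$, we can therefore fix $R$ so large that
\begin{equation}\label{eq-compare}
\Theta>\Theta^+\ \text{ where } 3/2\leq\abs s\leq2,\qquad\text{and}\qquad\Theta^+>\Theta\ \text{ on } O.
\end{equation}
Define a function on $Y$ by $\Phi=0$ on $\{z=o\}$, and elsewhere by
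\[ \Phi=\begin{cases}\Theta&\text{if }\abs s\leq2,\\
\max(\Theta,\Theta^+)&\text{if }\abs s\geq3/2.\end{cases}\]
By the first inequality in \eqref{eq-compare} this is well defined, and
\begin{equation}\label{eq-size} \rho^{-2}(M^+)^6\lesssim\Phi\lesssim\rho^{-2}M^6 ,\end{equation}
so $\Phi$ is continuous. Near a point with $s=\infty$ and $z\neq o$ we have $\Phi=\Theta^+$. By
Lemma~\ref{lem-strict}, $\Phi$ is thus strictly plurisubharmonic outside $\{z=o\}$. The second inequality
in \eqref{eq-compare} shows that $\Phi=\Theta^+=\Phi\circ h$ on $O$. Hence {\em $\Phi$ descends to a
continuous function on $Z$, which vanishes exactly on $E$ and is strictly plurisubharmonic
on $Z\setminus E$.}

\subsection{The Stein space}
\begin{prop}\label{prop-X}
For small $c>0$ there is a proper holomorphic map from $\{\Phi<c\}\subset Z$ onto a normal Stein
threefold $X$, which contracts $E$ to a point $p$ and maps $\{0<\Phi<c\}$ biholomorphically
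onto $X\setminus\{p\}$.
\end{prop}
\begin{proof}
By \eqref{eq-size} we may choose $c$ so that $\Phi\leq c$ implies $\rho\geq3R$ on $Y$. We claim
that each point of $Z$ with $\Phi\leq c$ has a representative in the compact set
\[ \left\{(z,s,v)\in Y\;\Big|\;\rho\geq3R,\ \abs v\leq\tfrac13,\ \abs{\zeta^js-1}\geq\tfrac13
\text{ for all } j\right\}.\]
If a representative has $\abs v>1/3$, we replace it by its image under $h$. If it has
$\abs{\zeta^js-1}<1/3$ for some $j$, then its class lies in the range of $h$, because $3R>\sqrt5R$, and we
replace it by a preimage. This proves the claim.

Therefore $\{\Phi\leq c\}$ and $E$ are compact, and $1/(c-\Phi)$ is an exhaustion of $\{\Phi<c\}$
which is strictly plurisubharmonic outside $E$. By the maximum principle, every irreducible compact
analytic set of positive dimension lies in $E$. The result now follows from $\S$\ref{sec-levi}.
\end{proof}
We identify $X\setminus\{p\}$ with the manifold $\{0<\Phi<c\}$.

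\subsection{A chain of Stein domains}\label{sec-chain}
For a point $y^0$ with positive coordinates, let
\[ Q=\left\{y\in\rl^2\;\Big|\;\abs{y_i-y_i^0}<y_i^0/10,\ i=1,2\right\},\]
and for $n\geq0$ let $T_n\subset B^*$ be the image of the tube $\{\Imag z\in\alpha^nQ\}$.
On $Q$ the function $\theta$ varies by less than $\tau/2$, and $\rho$ varies by a factor less than
$\sqrt5$. Hence
\[ T_n=\{\Imag z\in\alpha^nQ\}/\oo ,\]
and the $T_n$ are pairwise disjoint. They are $\Gamma$-invariant, and $f(T_n)=T_{n+1}$.

Assume that $y_1^0y_2^0$ is large. Let $Y_n$ be the image in $Z$ of the part of $Y$ lying over $T_n$,
and put
\[ U_N=Y_0\cup\dots\cup Y_N,\qquad U=\bigcup_{n\geq0}Y_n .\]
By \eqref{eq-size}, $\sup_U\Phi\to0$ as $y_1^0y_2^0\to\infty$. So we can arrange that $U$ lies in
$X\setminus\{p\}$, and in any prescribed neighborhood of $p$.

Since the $T_n$ are disjoint, $Y_n$ is a biholomorphic copy of the part of $Y/\Gamma$ over $T_n$.
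The outer collar of $Y_n$ coincides with the inner collar of $Y_{n+1}$, so that
\[ Y_n\cap Y_{n+1}\cong T_{n+1}\times A,\]
and there are no other intersections. Each $Y_n$ is connected, so $U_N$ and $U$ are domains.
The maps $\alpha^{-n}\Imag z:Y_n\to Q$ agree on the overlaps, and define a pluriharmonic map
$\eta:U\to Q$.

\begin{lem}\label{lem-stein}
Each $U_N$ is Stein.
\end{lem}
\begin{proof}
Let $\psi_Q\geq0$ be a convex exhaustion function of $Q$. On $Y_0$ and on $Y_N$ respectively, put
\[ \psi_{\rm in}=\max\left(12,\ \max_j\frac1{\abs{\zeta^js-1}-\frac14}\right),\qquad
\psi_{\rm out}=\max\left(6,\ \frac1{\frac12-\abs v}\right).\]
These functions are plurisubharmonic, because $(e^t-\frac14)^{-1}$ and $(\frac12-e^t)^{-1}$ are convex in
$t$ where they are positive. The first equals $12$ on the outer collar of $Y_0$, and the second equals
$6$ on the inner collar of $Y_N$. We extend them to $U_N$ by these constants. Then
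\[ \Phi+\psi_Q\circ\eta+\psi_{\rm in}+\psi_{\rm out}\]
is continuous and strictly plurisubharmonic on $U_N$. Each of its sublevel sets lies in the
union over $0\leq n\leq N$ of compact sets
\[ Y_n\cap\left\{\eta\in Q',\ \abs v\leq a_n,\ \abs{\zeta^js-1}\geq b_n\text{ for all }j\right\},\]
where $Q'\subset Q$ is compact, $a_N<1/2$, $b_0>1/4$, and the remaining $a_n$ and $b_n$ equal $1/3$.
So it is an exhaustion, and $\S$\ref{sec-levi} applies.
\end{proof}

\section{Proofs of Theorems~\ref{thm-union} and \ref{thm-range}}\label{sec-proofs}
In this section we take $y^0=r(\lambda^{-1},\lambda)$ with $r$ large. The reason is that infinitely many
$Y_n$ then contain reducible fibers:

\begin{lem}\label{lem-nodes}
There are points $w_l\in\hh^2$ with $\Imag w_l\to y^0$, such that $k(\alpha^{4l}w_l)=0$ for all large $l$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem-k}(d), $k$ has a zero $25^lw_l$ with $\abs{\Imag w_l-y^0}<25^{-l}$. Since
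$\alpha^4=25\varepsilon$, the point $\alpha^{4l}w_l$ is equivalent to it under $G$.
\end{proof}

The set $\{\abs s\leq1/4\}\subset Y_n$ is disjoint from both collars. Let $H$ be the closed
hypersurface of $U$ given in each $Y_n$ by $s=0$. Choose a smooth function $\chi$ of $\abs s$, equal to $1$
for $\abs s\leq1/8$ and to $0$ for $\abs s\geq1/4$. The $\Gamma$-invariant expressions
\[ \sigma=5^{n+1}\chi\,\frac{ds}s\qquad\text{on }Y_n\]
define a smooth $(1,0)$-form on $U\setminus H$. The form $g=\dbar\sigma$ vanishes near $H$, and so
extends by zero to a smooth $\dbar$-closed $(1,1)$-form on $U$. We will show that $g$ is not exact.

Suppose that $g=\dbar u$ with $u\in\mathcal{C}^\infty_{1,0}(U)$. Then $u$ is holomorphic near $H$, and
$\omega=\sigma-u$ is a holomorphic $1$-form on $U\setminus H$. The inner collar of $Y_n$ is the product
$T_n\times A$. Integration along its second factor gives a holomorphic function on $T_n$:
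\[ P_n(z)=\frac1{2\pi i}\int_{\{z\}\times\{\abs{s-1}=1/3\}}\omega .\]

\begin{lem}\label{lem-periods}
For $z\in T_n$ we have
\begin{equation}\label{eq-recursion}
P_{n+1}(f(z))=5^{n+1}+\sum_{j=0}^4P_n(\gamma^jz).
\end{equation}
If $k(z)=0$, both sides vanish.
\end{lem}
\begin{proof}
We pull $\omega$ back to the fiber of $Y$ over $z$. It has a simple pole at $s=0$ with residue $5^{n+1}$,
and no other pole. The map $\gamma^j$ carries the circle $\abs{\zeta^js-1}=1/3$ over $z$ to the circle
$\abs{s-1}=1/3$ over $\gamma^jz$. So the integral of $\omega$ over the former is $2\pi iP_n(\gamma^jz)$.

If $k(z)\neq0$, the circle $\abs v=1/3$ surrounds $s=0$ and these five circles in the $s$-plane. By
\eqref{eq-h} the integral over it is $2\pi iP_{n+1}(f(z))$, and the residue theorem gives
\eqref{eq-recursion}. By continuity, \eqref{eq-recursion} holds on all of $T_n$.

If $k(z)=0$, we apply the residue theorem on the component $\{v=0\}$, on which $\omega$ is holomorphic at
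$s=\infty$. It shows that the right hand side of \eqref{eq-recursion} is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-range}]
We continue to assume that $g=\dbar u$, and solve \eqref{eq-recursion} by separating the remaining
variables. The domain $T_0$ is a Reinhardt domain in $\cx^2/\oo\cong(\cx^*)^2$, so we have a Laurent
expansion
\[ P_0(w)=\sum_{\mu\in\oo^*}c_\mu\,\ee(\mu w),\qquad\Imag w\in Q,\]
in which the sum of the absolute values of the terms is bounded when $\Imag w$ stays in a compact
subset of $Q$. We claim that
\begin{equation}\label{eq-modes}
5^{-n}P_n(\alpha^nw)=n+\sum_{\mu\in\alpha^n\oo^*}c_\mu\,\ee(\mu w),\qquad\Imag w\in Q.
\end{equation}
Denote the left hand side by $S_n(w)$. Then \eqref{eq-recursion} reads
\[ S_{n+1}(w)=1+\frac15\sum_{j=0}^4S_n(w+j\alpha^{-n-1}).\]
For $\mu\in\alpha^n\oo^*$, the number $\tr(\mu\alpha^{-n-1})$ lies in $\frac15\zz$. Since
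$\alpha^{-1}\oo=\oo+\zz\alpha^{-1}$, it is an integer exactly when $\mu\in\alpha^{n+1}\oo^*$. The average
therefore preserves the modes $\ee(\mu w)$ with $\mu\in\alpha^{n+1}\oo^*$ and annihilates the others.
This proves \eqref{eq-modes} by induction.

Thus the constant mode grows linearly in $n$ while the rest stays bounded, and
$S_{4l+1}(w_l)=4l+O(1)$ for the points of Lemma~\ref{lem-nodes}. But $k(\alpha^{4l}w_l)=0$, so
$S_{4l+1}(w_l)=0$ by Lemma~\ref{lem-periods}. This contradiction shows that $g$ is not in the range of $\dbar$.

It remains to prove density. Let $\beta$ be a smooth $\dbar$-closed $(1,1)$-form on $U$, and let
$K\subset U$ be compact. Then $K\subset U_N$ for some $N$, and by Lemma~\ref{lem-stein} we can solve
$\dbar u=\beta$ on $U_N$. Multiplying $u$ by a cutoff function, we obtain a smooth form on $U$ whose
image under $\dbar$ agrees with $\beta$ near $K$.
\end{proof}

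\begin{proof}[Proof of Theorem~\ref{thm-union}]
Let $X$ be the space of Proposition~\ref{prop-X}, which is smooth outside $p$. By $\S$\ref{sec-chain}, the
$U_N$ form an increasing sequence of Stein domains in $X\setminus\{p\}$, and they lie in a given
neighborhood of $p$ if $r$ is large. Their union $U$ has $H^{1,1}_{\dbar}(U)\neq0$ by
Theorem~\ref{thm-range}, so it is not Stein, by Cartan's Theorem~B. Finally, $p$ is singular, since the
union problem has a positive answer in Stein manifolds \cite{dg}.
\end{proof}

\section{Hulls and further examples}
We conclude with a direct description of the failure of holomorphic convexity, a comparison with the
case in which no fiber is reducible, and the proof of Corollary~\ref{cor-affine}.

\subsection{A compact set with noncompact hull}
Let $U$ be as in $\S$\ref{sec-proofs}, and let $Q'\subset Q$ be a compact neighborhood of $y^0$.

\begin{prop}
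The $\mathcal{O}(U)$-hull of the compact set
\[ K=Y_0\cap\{\eta\in Q',\ \abs{s-1}=1/3\}\]
meets $Y_n$ for infinitely many $n$, and is therefore not compact.
\end{prop}
\begin{proof}
Let $n=4l$, with $l$ so large that $\Imag w_l\in Q'$. For $0\leq i\leq n$, let $F_i\subset T_i$ be the
preimage of $\alpha^{n+1}w_l$ under $f^{n+1-i}$. These sets are finite and $\Gamma$-invariant, and $k=0$ on $F_n$.
Let $\Sigma\subset U$ be the union of the fibers over $F_i$ for $i<n$, and of the components $\{v=0\}$
of the fibers over $F_n$. The pieces agree on the overlaps, and the last ones miss the outer collar
of $Y_n$. So $\Sigma$ is a closed analytic curve in $U$.

Removing from $\Sigma$ the points of $Y_0$ with $\min_j\abs{\zeta^js-1}<1/3$ leaves a compact bordered curve,
which meets $Y_n$ and has its boundary in $K$. Each of its irreducible components has nonempty
boundary, since $X$ is Stein. By the maximum principle it lies in the hull of $K$.
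\end{proof}

\subsection{Chains without reducible fibers}
By \eqref{eq-binom}, on the zero set of $k$ the distance of $\theta$ from $-\tau+4\tau\zz$ tends to $0$ as
$\rho\to\infty$. So if we choose $y^0$ in $\S$\ref{sec-chain} with $\theta=\tau/2$ and $\rho$ large, then
$k$ has no zeros on the closure of any $T_n$. This change restores the Stein property:

\begin{prop}
If $k$ has no zeros on the closure of any $T_n$, then $U$ is Stein.
\end{prop}
\begin{proof}
Let $\mathcal{G}(s)$ be the Green function, with pole at infinity, of the complement of the five discs
$\abs{\zeta^js-1}\leq1/3$, extended by zero to the discs. It is continuous, subharmonic on $\cx$, and invariant
under $s\mapsto\zeta s$. By hypothesis $\abs s$ is bounded on $Y_n$, so $\mathcal{G}$ defines a bounded
plurisubharmonic function there. Inductively, let $u_n$ be a positive multiple of this function, so large that
it exceeds $n$ and (if $n\geq1$) $\sup u_{n-1}$ wherever $\min_j\abs{\zeta^js-1}\geq2/5$.

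Put $\psi=\max(u_{n-1},u_n)$ on $Y_{n-1}\cap Y_n$, and $\psi=u_n$ at points lying in $Y_n$ only. On the
overlap, $\psi=u_{n-1}$ for $\abs{s-1}\leq1/3$ and $\psi=u_n$ for $\abs{s-1}\geq2/5$, where $s$ is the
coordinate of $Y_n$. So $\psi$ is continuous and plurisubharmonic on $U$, and $\psi\geq n-1$ on $Y_n$.
As in Lemma~\ref{lem-stein}, the function $\Phi+\psi_Q\circ\eta+\psi_{\rm in}+\psi$ is a strictly
plurisubharmonic exhaustion of $U$.
\end{proof}

\subsection{Example: Affine varieties}
\begin{proof}[Proof of Corollary~\ref{cor-affine}]
By Artin's theorems (\cite[Theorem~3.8]{ar2} and \cite{ar1}), the isolated singularity $(X,p)$ is
biholomorphic to the germ of an algebraic variety $V$ at a point, which we again call $p$. After shrinking,
$V$ is affine, normal, and smooth outside $p$. Theorem~\ref{thm-union} now gives the case $n=3$, with
$U\subset V\setminus\{p\}$.

Suppose that $V$, $p$ and $U=\bigcup U_N\subset V\setminus\{p\}$ form an example of dimension $n$. By
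resolution of singularities, the coordinate ring $\mathcal{A}$ of $V$ has an ideal $\mathcal{I}$ with zero set
$\{p\}$ whose blow-up is smooth. Consider $\Spec\bigoplus_{j\geq0}\mathcal{I}^j$. Over $V\setminus\{p\}$ it
is the product $(V\setminus\{p\})\times\cx$, and outside its zero section it is a $\cx^*$-bundle over the
blow-up. So it is smooth outside the point $p$ of the zero section. Its normalization $V'$ has just one point
above $p$, because the coordinate ring of $V'$ is nonnegatively graded with $\mathcal{A}$ in degree zero.

The variety $V'$ contains the Stein domains $U_N\times\cx$, whose union $U\times\cx$ is not Stein. By
\cite{dg} the point above $p$ is singular, and the induction is complete.
\end{proof}

\end{document}
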